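# The stability threshold of three-dimensional Couette flow for localized perturbations is 2/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Navier–Stokes equations on $\mathbb R^3$ near Couette flow, with viscosity $\nu$. Perturbations of size $c\nu^{2/3}/\log(1/\nu)$ in $W^{4,1}$ generate global solutions that return to Couette flow. For streamwise-periodic perturbations the corresponding exponent is $1$. We also prove that $2/3$ is optimal in every $W^{m,1}$, $m\ge6$: slightly larger perturbations can undergo norm inflation through a cascade of echoes.

## 1. Introduction

Write the velocity as $(y,0,0)+u$. The perturbation solves
$$
\partial_tu+y\partial_xu+u_2e_1+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \nabla\cdot u=0,\qquad u(0)=u_0 \tag{1}
$$
on $\mathbb R^3$. As usual, regularity is measured on the profile
$$U(t,x,y,z)=u(t,x+ty,y,z).$$
The transition threshold problem [TTRD, BGM1] asks for the exponent $\gamma$ such that data much smaller than $\nu^\gamma$ are stable, while larger data need not be.

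### Previous results

* **Periodic in $x$.** On $\mathbb T\times\mathbb R\times\mathbb T$, Bedrossian, Germain and Masmoudi obtained $\gamma=1$ for Gevrey data [BGM2] and $\gamma\le3/2$ for Sobolev data [BGM1]. Wei and Zhang proved $\gamma\le1$ in $H^2$ [WZ]. The exponent $1$ was extended to the periodic channel [CWZ] and to $\mathbb T\times\mathbb R^2$ [CYY]. It is dictated by the lift-up of the $x$-independent mode.
* **Exponents below 1.** These are known with additional physics, such as rotation [CDW]. With rotation, [LSWWZ] proves stability for every $\gamma>2/3$ on $\mathbb T\times\mathbb R^2$, and describes obtaining $\gamma<1$ for Navier–Stokes itself as a challenging problem. Without rotation, [BGM3] follows periodic Gevrey data of size $\varepsilon\le\nu^{2/3+}$ up to the finite time $c/\varepsilon$.
* **Unbounded in $x$.** In three dimensions the quantitative bounds I know concern the channel, with exponents $21/4$ [KLH] and $3$ or $4$, depending on the component [LK]. I know of no threshold result on $\mathbb R^3$. In two dimensions, Arbon and Bedrossian [AB] obtained $1/2$ up to a logarithm, and Li, Liu and Zhao [LLZ] obtained $1/3+$ on $\mathbb R^2$.
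* **Optimality.** Li, Masmoudi and Zhao [LMZ] proved, through transient growth, that $1/2$ is optimal in two dimensions at low regularity.

### New results

Throughout, $0<\nu\le1$ and $L=1+\log(1/\nu)$.

**Theorem 1 (stability).** For every integer $m\ge0$ there are $c,C>0$, independent of $\nu$, with the following property. If $u_0$ is divergence free and
$$\varepsilon:=\|u_0\|_{W^{m+4,1}(\mathbb R^3)}\le c\,\nu^{2/3}/L,$$
then (1) has a unique global solution, smooth for $t>0$. It satisfies
$$
\sup_{t\ge0}\|U(t)\|_{C^m}+\int_0^\infty\|U_2(t)\|_{C^m}\,dt\le CL\varepsilon,
\qquad
\|(U_2,U_3)(t)\|_{C^m}\le \frac{C\varepsilon}{(1+\nu^{1/3}t)^{1/2}},
$$
and $\|U(t)\|_{C^m}\to0$ as $t\to\infty$. If $m\ge1$, then also $\|\nabla u(t)\|_{L^\infty}\le C\nu^{1/3}$ for all $t$.

**Theorem 2 (instability).** Let $\gamma<2/3$ and let $m\ge0$ be an integer. For every sufficiently small $\nu$ there is a nonzero real divergence-free Schwartz field $u_0$ with $\|u_0\|_{W^{m,1}}\le\nu^\gamma$ whose solution is smooth up to $t_*=2\nu^{-1/3}$ and satisfies
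$$
\|u(t_*)\|_{L^\infty}\ge\nu^{-1/200}\|u_0\|_{W^{m,1}},\qquad \|U(t_*)\|_{C^2}\ge\nu^{-1/200}.
$$

**Corollary.** Fix $m\ge6$. Take the supremum of $\|U(t)\|_{C^2}$ over all data with $\|u_0\|_{W^{m,1}}\le\nu^\gamma$ and all times of existence. As $\nu\to0$, this supremum tends to $0$ if $\gamma>2/3$ and to $\infty$ if $\gamma<2/3$.

Instability here means amplification by a power of the Reynolds number and inflation of the profile. Nothing is claimed after time $t_*$. I do not know whether the logarithm in the hypothesis of Theorem 1 can be removed.

### Method and credit

Theorem 1 builds on the key idea of Arbon and Bedrossian [AB] for a continuum of streamwise frequencies. Each frequency carries its own decay rate, a polynomial time weight, and a time-integrated inviscid damping bound. Low frequencies are controlled by a supremum in frequency taken *outside* the time integrals.

We implement this with Kelvin's explicit propagator and Fourier $L^1$ and $L^\infty$ norms, in the spirit of [LS, LL]. In three dimensions the supremum has a new effect. Lift-up amplifies the streamwise frequency $k$ by about $(|k|+\nu)^{-1}$, and the integral of this factor over bounded $k$ is only logarithmic.

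Theorem 2 uses a chain of echoes driven by a low-frequency wave, as in [B, DM]. The comparison of the time scales $\varepsilon^{-1/2}$ and $\nu^{-1/3}$ appears as a heuristic in [BGM3]. The new ingredient is a weight in which the full Picard series converges for data above the threshold.

## 2. The linear propagator

Write $U=\int V(t,\xi)e^{i\xi\cdot(x,y,z)}d\xi$, and set
$$
\xi=(k,\eta,l),\quad \kappa=(k,l),\quad h=|\kappa|,\quad \eta_t=\eta-kt,\quad \xi_t=(k,\eta_t,l).
$$
We ignore the null set $k=0$ and write $\langle a\rangle=(1+a^2)^{1/2}$. Equation (1) becomes
$$
\partial_tV+\nu|\xi_t|^2V+V_2e_1+i\xi_t\hat p=F,\qquad \xi_t\cdot V=0,
$$
where $F=-i\int(\xi_t\cdot V(\xi'))V(\xi-\xi')\,d\xi'$.

The classical unknowns $q=|\xi_t|^2V_2$ and $w=lV_1-kV_3$ eliminate the pressure:
$$
\begin{aligned}
(\partial_t+\nu|\xi_t|^2)q&=h^2F_2-\eta_t(kF_1+lF_3),\\
(\partial_t+\nu|\xi_t|^2)w&=-lV_2+lF_1-kF_3.
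\end{aligned}\tag{2}
$$
The velocity is recovered from
$$
V_1=\frac{lw-k\eta_tV_2}{h^2},\qquad V_2=\frac q{|\xi_t|^2},\qquad V_3=-\frac{kw+l\eta_tV_2}{h^2}. \tag{3}
$$

For $s\le t$ put $\tau=t-s$ and
$$
E=E(t,s,\xi)=\exp\Big(-\nu\int_s^t|\xi_{t'}|^2dt'\Big),\qquad I=\int_s^t\frac{h|\xi_s|}{|\xi_{t'}|^2}\,dt',\qquad \dot I=\partial_tI .
$$
For $f\in\mathbb C^3$ let $q_f=h^2f_2-\eta_s(kf_1+lf_3)$ and $w_f=lf_1-kf_3$. Define $S(t,s,\xi)f$ by (3), with
$$
q=Eq_f,\qquad w=E\Big(w_f-lq_f\int_s^t|\xi_{t'}|^{-2}dt'\Big).
$$
Then (1) reads
$$V=V^{(1)}+\mathcal B(V,V),\qquad V^{(1)}=S(t,0,\xi)\hat u_0,\tag{4}$$
where, with $\xi''=\xi-\xi'$,
$$
\mathcal B(V,\tilde V)(t,\xi)=-i\int_0^tS(t,s,\xi)\int\big(\xi_s\cdot V(s,\xi')\big)\tilde V(s,\xi'')\,d\xi'ds .
$$

**Lemma 3.** Let $|k|/h\le\theta\le1$. Put $|f|_\theta=\theta|f_1|+|f_2|+|f_3|$ and $A_\theta=1+|\xi_s|/|\xi_t|+\theta I$. Then:

(a) $|(Sf)_2|\le E\dot I|f|_\theta$ and $|Sf|_\theta\lesssim EA_\theta|f|_\theta$.

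(b) $\dot I\le|\xi_s|/|\xi_t|\le1+|k|\tau/|\xi_t|$ and $I\le\pi\min(\tau,|\xi_s|/|k|)$.

(c) If $\eta_s\eta_t\ge0$, then $I\le\frac\pi2h\tau/|\xi_t|$.

(d) $E\le\exp\big(-c\nu\tau(|\xi_s|^2+k^2\tau^2)\big)$.

*Proof.* Since $|k|\le\theta h$, we have $|q_f|\le h|\xi_s||f|_\theta$ and $\theta|w_f|\le h|f|_\theta$. By (3), $|V|_\theta\lesssim(|\xi_t||V_2|+\theta|w|)/h$. This gives (a).

Let $\varphi\in[0,\pi]$ be the angle between $\xi_s$ and $\xi_t$. Integration gives $I=|\xi_s|\varphi/|k|$. Moreover $|k|\tau=|\xi_s-\xi_t|\ge|\xi_s|\varphi/\pi$. Together with the triangle inequality, this gives (b).

Under the hypothesis of (c), $\varphi\le\pi/2$. Hence $\varphi\le\frac\pi2\sin\varphi=\frac\pi2h|k|\tau/(|\xi_s||\xi_t|)$.

Finally, (d) follows from $\int_s^t\eta_{t'}^2dt'\ge\tau(\eta_s^2+\eta_t^2)/6$. ∎

On a bounded time interval, Lemma 3 gives $|S|\le Ce^{-c\tau|\xi|^2}$, with constants depending on $\nu$ and the interval. The standard theory of mild solutions therefore applies, using Gronwall's lemma with kernel $\tau^{-1/2}$. A solution of (4) in $L^\infty_{\rm loc}(L^1_\xi)$ is unique in that class. If $u_0\in L^2$ is real, then $u$ is real, has finite energy, and is smooth for $t>0$. "Solution" always refers to this class.

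Both theorems use the Picard series $V^{(j)}=\sum_{0<i<j}\mathcal B(V^{(i)},V^{(j-i)})$. If $\mathcal B$ has norm at most $C_*$ on a Banach space, counting binary trees gives
$$\|V^{(j)}\|\le(4C_*)^{j-1}\|V^{(1)}\|^j.\tag{5}$$
So if $4C_*\|V^{(1)}\|\le1/2$, then $V=\sum_jV^{(j)}$ solves (4) and $\|V\|\le2\|V^{(1)}\|$.

## 3. Proof of Theorem 1

Constants in this section depend only on $m$. Define the following functions of $\kappa$:
$$
K=|k|+\nu h^3,\qquad N=(K/\nu)^{1/3},\qquad \lambda=\nu N^2,\qquad \theta=\min(1,K/h),
$$
$$
B=h^{-4/3}\langle h\rangle^{-5/3},\qquad \Phi=B/\theta.
$$
Here $\lambda=\nu^{1/3}K^{2/3}$ is the decay rate and $1/\theta$ measures lift-up. Note that $N\ge h$.

Primes denote evaluation at $\kappa'$ and $\kappa''=\kappa-\kappa'$. We write $K_*=\max(K',K'')$, so that $K\lesssim K_*$.

Let $\varpi=(1+|\xi|)^m(1+\lambda t)$. Then
$$\varpi(t,\xi)\le(1+\lambda\tau)\varpi(s,\xi),\qquad \varpi(s,\xi)\lesssim\varpi(s,\xi')\varpi(s,\xi'').\tag{6}$$
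For fixed $\kappa$ write $\|f\|_p=\|\varpi f\|_{L^p_t((0,\infty);L^1_\eta)}$. Define
$$
X[V](\kappa)=\big\||V|_\theta\big\|_\infty+\lambda\big\||V|_\theta\big\|_1+\frac Kh\|V_2\|_1,\qquad
\|V\|_{\mathcal X}=\operatorname*{ess\,sup}_\kappa\frac{X[V]}{B}.
$$

### 3.1 Linear bounds

**Lemma 4.** Let $M=N+|\xi_s|$ and $\tilde S=(1+\lambda\tau)S$. Then
$$
|\tilde Sf|_\theta\lesssim\min\Big(1+\frac{K\tau}h,\ \frac Nh,\ \frac{|\xi_s|}h\Big)e^{-c\nu M^2\tau}|f|_\theta,\tag{7}
$$
$$
\int_s^\infty|(\tilde Sf)_2|\,dt\lesssim\min\Big(\frac1{\nu M^2},\ \frac{|\xi_s|}K\Big)|f|_\theta.\tag{8}
$$

*Proof.* We have $\lambda\le\nu^{1/3}|k|^{2/3}+\nu h^2$ and $\nu k^2\tau^3\ge\nu^{1/3}|k|^{2/3}\tau-1$. Lemma 3(d) therefore gives $E\lesssim e^{-c\nu M^2\tau}$. Powers of $1+\lambda\tau$ are absorbed by decreasing $c$.

By Lemma 3(b),
$$A_\theta\lesssim1+K\tau/h=1+(N/h)\lambda\tau.$$
Using $\theta\le|k|/h+\nu h^2$, we also get $A_\theta\lesssim|\xi_s|/h+\lambda\tau$. This proves (7).

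Integration by parts and Lemma 3(b) give
$$
\int_0^\infty\dot Ie^{-c\nu M^2\tau}d\tau=c\nu M^2\int_0^\infty Ie^{-c\nu M^2\tau}d\tau\lesssim\min\Big(\frac1{\nu M^2},\frac{|\xi_s|}{|k|}\Big).
$$
Since $1/(\nu M^2)\le|\xi_s|/(\nu h^3)$, this proves (8). ∎

As $|\hat u_0|\lesssim\varepsilon(1+|\xi|)^{-m-4}$, Lemma 4 yields
$$
X[V^{(1)}]\lesssim h^{-1}\int(1+|\xi|)^{m+1}|\hat u_0|\,d\eta\lesssim\varepsilon h^{-1}\langle h\rangle^{-2}\le\varepsilon B.\tag{9}
$$

### 3.2 Convolution bounds

**Lemma 5.** The following hold, with integrals and convolutions over $\mathbb R^2$.

(a) $\int(1+|k|^{-1/3})B\,d\kappa\lesssim1$ and $\int\Phi\,d\kappa\lesssim L$.

(b) $\int K_*^{-1/3}B'B''\,d\kappa'\lesssim B$.

(c) $\theta K^{-1/3}\big(\Phi*B+\theta\,(\Phi*\Phi)\big)\lesssim LB$.

*Proof.* The first bound in (a) follows in polar coordinates. For (b), by symmetry we may restrict to $h''\ge h/2$. There $B''\lesssim B$ and $K_*\ge|k'|$, so the first bound in (a) applies.

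Put $H=\theta h=\min(h,K)$ and $a=\min(h,\nu h^3)$. Then
$$H\approx|k|+a,\qquad H\lesssim H'+H'',\qquad \Phi=hB/H.$$
Since $a\ge\nu\min(1,|l|^3)$, we have, uniformly in $k_0$,
$$
\int\frac{\langle k-k_0\rangle^{-5/6}}{H}\,dk\lesssim L(1+|l|^{-1/10}).\tag{10}
$$
To see this, integrate directly on $|k|\le1$ and use Cauchy–Schwarz on $|k|\ge1$. We also have
$$hB\le|l|^{-1/3}\langle h\rangle^{-5/3},\qquad\langle h\rangle^{-5/3}\le\langle k\rangle^{-5/6}\langle l\rangle^{-5/6}.$$
With (10), these bounds give $\int\Phi\lesssim L$. Since $\max(h',h'')\ge h/2$, they also give
$$
\Phi*(hB)\lesssim L\langle h\rangle^{-5/3}\int\frac{1+|l'|^{-1/10}}{|l'|^{1/3}|l''|^{1/3}}\Big(\langle l'\rangle^{-5/6}+\langle l''\rangle^{-5/6}\Big)dl'.
$$
The fraction is $\lesssim|l'|^{-2/3}+|l'|^{-13/15}+|l''|^{-2/3}$, which is bounded in $L^1+L^2$. The other factor is bounded in $L^\infty\cap L^2$. Hence
$$h^{-1}\,\Phi*(hB)\lesssim Lh^{1/3}B.\tag{11}$$

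Because $H\lesssim H'+H''$, the left side of (11) controls $\theta(\Phi*\Phi)$. It also controls the part of $\int\Phi'B''d\kappa'$ where $h''\ge h/2$. Since $\theta K^{-1/3}\le h^{-1/3}$, these contributions satisfy (c).

It remains to treat the part of $\int\Phi'B''d\kappa'$ where $h''<h/2$. There $h'\approx h$, so
$$\Phi'\lesssim\frac{hB}{|k'|+a},\qquad B''\le\min(1,h^{1/3})(h'')^{-5/3}.$$
Integrate in $l''$ and use $\theta K^{-1/3}h\le H^{2/3}$. The contribution to (c) is at most a constant times
$$
BH^{2/3}\min(1,h^{1/3})\int\frac{|k''|^{-2/3}}{|k-k''|+a}\,dk''.
$$
Splitting at $|k''|=(|k|+a)/2$ and $|k''|=2(|k|+a)$ bounds the integral by $CH^{-2/3}\log(2+h/a)$. Finally, $h/a=\max(1,(\nu h^2)^{-1})$, so $\min(1,h^{1/3})\log(2+h/a)\lesssim L$. ∎

### 3.3 The bilinear estimate

**Proposition 6.** $\|\mathcal B(V,\tilde V)\|_{\mathcal X}\lesssim\nu^{-2/3}L\,\|V\|_{\mathcal X}\|\tilde V\|_{\mathcal X}$.

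*Proof.* Assume both norms equal $1$. Fix $\kappa$ and $\kappa'$. Let $F$ and $Z=\int_0^tSF\,ds$ be the corresponding contributions to the forcing and to $\mathcal B$, integrated in $\eta'$ but not in $\kappa'$.

Put $\rho'=1+\theta/\theta'$ and $\rho''=1+\theta/\theta''$. For any vector $f$,
$$|\xi_s\cdot f|\le|\xi_s||f_2|+h|f|_\theta,\qquad |f|_\theta\le\rho'|f|_{\theta'},\qquad |f|_\theta\le\rho''|f|_{\theta''}.$$
Thus $|F|_\theta\le|\xi_s|f_1+hf_2$, where
$$
f_1=\rho''\,|V_2(\kappa')|*_\eta|\tilde V(\kappa'')|_{\theta''},\qquad
f_2=\rho'\rho''\,|V(\kappa')|_{\theta'}*_\eta|\tilde V(\kappa'')|_{\theta''}.
$$
Clearly $f_1\le f_2$. By (6) and the inequalities of Young and Hölder,
$$
\|f_1\|_1\lesssim\frac{\rho''}{\theta'}B'B'',\qquad
\|f_2\|_\infty+\nu^{1/3}K_*^{2/3}\|f_2\|_1\lesssim\rho'\rho''B'B''.\tag{12}
$$

By (7) and (8), the time-integrated parts of $X[Z]$ satisfy
$$
\lambda\big\||Z|_\theta\big\|_1+\frac Kh\|Z_2\|_1\lesssim\frac{N^3}h\big\|M^{-2}|F|_\theta\big\|_1\le\frac{N^2}h\|f_1\|_1+N\|f_2\|_1 .
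$$
For the supremum in time, the first two alternatives in (7) give
$$|\tilde SF|_\theta\lesssim\big((\nu\tau)^{-1/2}+N^2/h\big)f_1+Nf_2.$$
Use the elementary bound $\int_0^t\tau^{-1/2}|f(s)|ds\lesssim\|f\|_{L^1}^{1/2}\|f\|_{L^\infty}^{1/2}$. Altogether,
$$
X[Z]\lesssim\frac{N^2}h\|f_1\|_1+N\|f_2\|_1+\nu^{-1/2}\|f_2\|_1^{1/2}\|f_2\|_\infty^{1/2}.
$$

By (12), the last two terms are $\lesssim\nu^{-2/3}K_*^{-1/3}\rho'\rho''B'B''$. If $K>2h$, then $N\lesssim h$, so the first term is controlled by the second. If $K\le2h$, then $N^2/h\le2\nu^{-2/3}\theta K^{-1/3}$. In both cases
$$
X[Z]\lesssim\nu^{-2/3}\Big(\frac{\theta}{K^{1/3}}\frac{\rho''}{\theta'}+\frac{\rho'\rho''}{K_*^{1/3}}\Big)B'B''.
$$
Expand $\rho'$ and $\rho''$, use $K\lesssim K_*$, and integrate in $\kappa'$. The result is
$$
X[\mathcal B(V,\tilde V)]\lesssim\nu^{-2/3}\Big[\int\frac{B'B''}{K_*^{1/3}}\,d\kappa'+\frac\theta{K^{1/3}}\big(\Phi*B+\theta(\Phi*\Phi)\big)\Big].
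$$
Lemma 5 completes the proof. ∎

### 3.4 Conclusion

By (5), (9) and Proposition 6, there is a global solution with $\|V\|_{\mathcal X}\lesssim\varepsilon$. Fourier inversion gives
$$
\|U(t)\|_{C^m}\lesssim\varepsilon\int\frac{\Phi\,d\kappa}{1+\lambda t},\qquad
\|(U_2,U_3)(t)\|_{C^m}\lesssim\varepsilon\int\frac{B\,d\kappa}{1+\lambda t},\qquad
\int_0^\infty\|U_2\|_{C^m}dt\lesssim\varepsilon\int\Phi\,d\kappa.
$$
The assertions about $U$ follow from Lemma 5(a), dominated convergence, and the inequality $1+\lambda t\ge(\nu^{1/3}t)^{1/2}|k|^{1/3}$.

Finally, $|\xi_t|\lesssim\nu^{-1/3}(1+|\xi|)(1+\lambda t)$. For $m\ge1$ this gives $\|\nabla u\|_{L^\infty}\lesssim\nu^{-1/3}L\varepsilon\lesssim\nu^{1/3}$. Theorem 1 is proved. ∎

## 4. A norm for data above the threshold

Fix $0<\delta\le\min(2-3\gamma,1/3000)$, and set
$$
T=\nu^{-1/3},\qquad \Lambda=T^\delta,\qquad \Omega=T^{1/48},\qquad R=T^{1/2}=\Omega^{24}.
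$$
We work on $[0,2T]$ with $T$ large. From now on Lemma 3 is used with $\theta=1$. We write $|f|=|f|_1$ for velocity vectors and $A=A_1$, so that $A\lesssim1+\tau$.

Let $n=n(\xi)$ be the integer nearest to $\eta/T$. Define
$$
\varrho=1+h+|\eta-nT|,\qquad G=\Lambda^{|k|}\Omega^{|n|},\qquad g=\max(G/\Omega^2,\,1/G).
$$
Primes now denote evaluation at $\xi'$ and $\xi''$. Since $G/\Omega^2\le g\le G$ and $|n|\le|n'|+|n''|+1$, we have
$$\varrho\le\varrho'+\varrho'',\qquad g\le\Omega^5g'g''.\tag{13}$$
Note also that $g\ge\Omega^{-1}$, and that $g=G/\Omega^2$ when $n\ne0$.

Let $r(t,\xi)=\min_{0\le t'\le t}|\eta_{t'}|$. Call $\xi$ *active* at time $t$ if $r(t,\xi)\le R$. Put $\chi(t,\xi)=1$ if $\xi$ is active, and $\chi(t,\xi)=\Omega^6$ otherwise. Define
$$
W=e^{(3-t/T)\varrho}g\chi,\qquad
Y[V](\xi)=\sup_{0\le t\le 2T}W|V|+\int_0^{2T}W\Big(|V_2|+\frac\varrho T|V|\Big)dt,
$$
$$
\mathcal N(f)=\iint\big(\|f\|_{L^1_k}+\|f\|_{L^2_k}\big)d\eta\,dl,\qquad \|V\|_{\mathcal Y}=\mathcal N(Y[V]).
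$$
Since $W\ge\Omega^{-1}$, this norm controls $L^\infty_tL^1_\xi$.

**Proposition 7.** There is an absolute constant $C\ge1$ such that
$$\|\mathcal B(V,\tilde V)\|_{\mathcal Y}\le CT^2\log T\,\|V\|_{\mathcal Y}\|\tilde V\|_{\mathcal Y}.$$
If $\mathcal B(V,\tilde V)$ is supported in $\{n=0\}$, the bound improves by a factor $\Omega^{-1}$.

*Proof.* **Step 1: the weights.** Let
$$
\omega=\frac{W(t,\xi)}{W(s,\xi')W(s,\xi'')},\qquad
\Gamma(\xi)=\mathbf 1_{n\ne0}+\Omega^{-1}+\Omega^5\mathbf 1_{|k|\le T^{-1/4}}.
$$
We claim that
$$\omega A^{1/2}\lesssim T^{1/2}e^{-\varrho\tau/(2T)}\,\Gamma.\tag{14}$$
Put $\alpha=T^{-1}Ae^{-\varrho\tau/T}$, so that $\alpha\lesssim1/T+1/\varrho\lesssim1$. It suffices to prove
$$
\Xi:=\alpha^{1/2}e^{-(\varrho'+\varrho''-\varrho)}\,\frac g{g'g''}\,\frac{\chi(t,\xi)}{\chi(s,\xi')\chi(s,\xi'')}\lesssim\Gamma.
$$
In each case below we assume that no earlier case applies. Cases 1–4 use (13).

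*Case 1: $\xi$ is inactive at time $t$.* Then $\eta_s\eta_t>0$ and $|\xi_t|>R$. Lemma 3(b,c) gives $A\lesssim1+h\tau/R$, so $\alpha\lesssim1/R$. Hence $\Xi\lesssim\Omega^{-12+5+6}=\Omega^{-1}$.

*Case 2: $\xi'$ or $\xi''$ is inactive at time $s$.* Then $\Xi\lesssim\Omega^{5-6}=\Omega^{-1}$.

*Case 3: $\varrho'+\varrho''\ge R$.* If $\varrho\ge R/2$, then $\alpha\lesssim1/R$. Otherwise the exponential in $\Xi$ is at most $e^{-R/2}$. Either way, $\Xi\lesssim\Omega^{-1}$.

*Case 4: $r(s,\xi)\le3R$.* Here $h\le R$. We first show that $A\lesssim R/|k|$.

* If $k\eta_s>0$, then $|\eta_s|=r(s,\xi)$. So $|\xi_s|\le4R$, and we use Lemma 3(b) and $|\xi_t|\ge|k|$.
* If $k\eta_s\le0$, then $\eta_s\eta_t\ge0$ and $|\xi_t|\ge\max(|\xi_s|,|k|\tau)$, and we use Lemma 3(c).

For $|k|>T^{-1/4}$ it follows that $\alpha\lesssim T^{-1/4}=\Omega^{-12}$, so $\Xi\lesssim\Omega^{-1}$. For $|k|\le T^{-1/4}$ we simply use $\Xi\lesssim\Omega^5$.

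*Case 5: all remaining interactions.* Now $|\eta|\ge r(s,\xi)>3R$ and $\varrho<R$, so $n\ne0$. Since $\varrho'+\varrho''<R<T/2$, we have $n=n'+n''$. Changing the signs of all frequencies if necessary, assume $n\ge1$. Then $\eta_s>3R$, and $r(t,\xi)\le R$ forces $k>0$.

Both inputs are active at time $s$. If $k',k''\ge0$, then $\eta'_s,\eta''_s\le R$, which contradicts $\eta_s>3R$. So, after exchanging the inputs if necessary, $k''<0<k'$. Since $\xi''$ is active, $\eta''\le R$, and hence $n''\le0$. Therefore
$$|k|=|k'|-|k''|,\qquad |n|=|n'|-|n''|,\qquad n'\ge1.$$
It follows that $g=g'/G''\le g'g''$. Thus $\Xi\lesssim1$, and (14) is proved.

**Step 2: time integration.** Fix $\xi,\xi'$ and let $Z(t)$ be the corresponding contribution to $\mathcal B(V,\tilde V)(t,\xi)$. Put
$$
f_1(s)=(W|V_2|)(s,\xi')\,(W|\tilde V|)(s,\xi''),\qquad f_2(s)=(W|V|)(s,\xi')\,(W|\tilde V|)(s,\xi'').
$$
Since $f_1\le f_2$ and $\varrho\le\varrho'+\varrho''$,
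$$
\|f_1\|_{L^\infty}+\Big(1+\frac\varrho T\Big)\|f_1\|_{L^1}+\frac\varrho T\|f_2\|_{L^1}\lesssim Y[V](\xi')\,Y[\tilde V](\xi'').\tag{15}
$$

Because $\nu^{-1/2}=T^{3/2}$, Lemma 3(d) gives $A^{1/2}E|\xi_s|\lesssim T^{3/2}(1+\tau^{-1/2})$. Also $A^{1/2}h\lesssim T^{1/2}\varrho$. Lemma 3(a) and (14) now yield
$$
\begin{aligned}
W|Z(t)|&\lesssim\int_0^t\omega EA\,\big(|\xi_s|f_1+hf_2\big)\,ds\\
&\lesssim T^2\Gamma\int_0^te^{-\varrho\tau/(2T)}\Big[(1+\tau^{-1/2})f_1+\frac\varrho Tf_2\Big]ds.
\end{aligned}
$$
Since $1+I\le A$, the same bound holds for $W|Z_2(t)|$ with an extra factor $\dot I/(1+I)$ in the integrand. By Lemma 3(b) and direct integration,
$$
\int_s^{2T}\frac{\dot I}{1+I}(1+\tau^{-1/2})\,dt\lesssim\log T,\qquad
\frac\varrho T\int_0^\infty e^{-\varrho\tau/(2T)}\tau^{-1/2}d\tau\lesssim\Big(\frac\varrho T\Big)^{1/2}.
$$
Together with (15), these estimates bound all three parts of $Y[Z]$. Integrating in $\xi'$ gives
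$$Y[\mathcal B(V,\tilde V)]\lesssim T^2\log T\;\Gamma\;\big(Y[V]*Y[\tilde V]\big).$$

**Step 3: frequency integration.** Young's inequality gives $\mathcal N(f*\tilde f)\le\mathcal N(f)\mathcal N(\tilde f)$. Using $L^2_k*L^2_k\subset L^\infty_k$, it also gives
$$\mathcal N\big(\mathbf 1_{|k|\le T^{-1/4}}(f*\tilde f)\big)\lesssim T^{-1/8}\mathcal N(f)\mathcal N(\tilde f).$$
Since $T^{-1/8}=\Omega^{-6}$, both assertions follow. ∎

## 5. Proof of Theorem 2

Fix an integer $J\ge(m+1)/\delta$. A constant $0<\beta\le1/(10J^2)$ will be fixed below. Let $b\ge0$ be smooth, supported in $\{|\xi|\le\beta\}$, with $\int b=1$. Define
$$
P_0=-i\,b(\xi+e_1)\,\mathbf p(\xi),\qquad \mathbf p(\xi)=(-l/k,\,0,\,1),
$$
$$
Q_0=b\big(\xi-(J,T,1)\big)\,\mathbf q(\xi),\qquad \mathbf q(\xi)=|\xi|^{-2}\big(-k\eta/h^2,\ 1,\ -l\eta/h^2\big).
$$
Both are divergence free. The vector $\mathbf q$ corresponds to $q=1$ and $w=0$. Let
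$$P=S(t,0)P_0=E(t,0)P_0,\qquad Q=S(t,0)Q_0,$$
$$\mathcal LV=T^{-2}\big(\mathcal B(P,V)+\mathcal B(V,P)\big).$$

Choose a smooth $\psi$ equal to $1$ on $\{|\xi|\le J\beta\}$ and supported in $\{|\xi|\le2J\beta\}$. We measure the last echo with the functional
$$\ell(V)=\int\psi\big(\xi-(1,T,1)\big)V_3(2T,\xi)\,d\xi.$$

### 5.1 The echo chain

**Lemma 8.** There is $c_J>0$ such that $\operatorname{Re}\ell(\mathcal L^{J-1}Q)\ge c_J$ whenever $\beta$ and $1/T$ are small enough in terms of $J$.

*Proof.* Choose $\xi^J$ within $\beta$ of $(J,T,1)$, and $p^{J-1},\dots,p^1$ within $\beta$ of $-e_1$. Put $\xi^j=\xi^{j+1}+p^j$.

Let $v^J=S(t,0,\xi^J)\mathbf q(\xi^J)$. For $j<J$, let $v^j$ solve (2)–(3) at frequency $\xi^j$, with zero data and forcing
$$
F=-T^{-2}E(t,0,p)\big[(\xi^j\cdot\mathbf p)\,v+(p_t\cdot v)\,\mathbf p\big].\tag{16}
$$
Here $p=p^j$, $\mathbf p=\mathbf p(p)$, $p_t=(p_1,p_2-p_1t,p_3)$ and $v=v^{j+1}$. This is the forcing in $\mathcal L$, because $\mathbf p_2=0$ and $\xi^{j+1}_t\cdot v=0$. Consequently $\ell(\mathcal L^{J-1}Q)$ is the average of $v^1_3(2T)$ over the chosen frequencies, with respect to a probability density.

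It therefore suffices to show that $v_3^1(2T)$ tends to a fixed positive number along every sequence with $T\to\infty$, $\beta\to0$ and arbitrary admissible frequencies. In this proof, constants depend only on $J$.

Let $t_j=\eta^j/k^j$. Then $t_j/T\to1/j$. Since $\nu T^3=1$, we have uniformly
$$
E(T\sigma,T\sigma',\xi^j)\to E_j(\sigma,\sigma'):=\exp\Big(-\int_{\sigma'}^\sigma(1-jx)^2dx\Big),\qquad E(T\sigma,0,p)\to e^{-\sigma^3/3}.
$$
We prove the following by descending induction on $j$.

(i) On $[0,2T]$, $|v^j|\lesssim1$ and $|v^j_2(t)|\lesssim\langle t-t_j\rangle^{-2}$.

(ii) $\int_0^{2T}v_2^j\,dt\to D_j$ for a constant $D_j>0$.

(iii) For $\sigma\in[0,2]\setminus\{1/j\}$, $v^j(T\sigma)\to H_j(\sigma)(-1,0,j)$, where
$$H_j(\sigma)=\frac{D_j}{j^2+1}E_j(\sigma,1/j)\mathbf 1_{\sigma>1/j}.$$

These assertions follow from two facts about the unknowns $q^j,w^j$ of $v^j$:

(A) $q^j$ is bounded, and $q^j(t_j+t')\to C_j>0$ for every fixed $t'$.

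(B) $w^j(t)=-l^j\int_0^tE(t,s,\xi^j)v_2^j(s)\,ds+o(1)$, uniformly in $t$.

Indeed, (A), (B) and (3) give (i). Dominated convergence gives (ii), with
$$D_j=C_j\int_{\mathbb R}\frac{dx}{j^2+1+j^2x^2}.$$
By (i), the integral in (ii) concentrates at $t/T=1/j$. For $\sigma\ne1/j$ we therefore have $w^j(T\sigma)\to-(j^2+1)H_j(\sigma)$ and $\eta^j_{T\sigma}v_2^j(T\sigma)\to0$. Now (3) gives (iii).

For $j=J$ we have $q^J=E(t,0,\xi^J)$ and $w^J(0)=0$, so (A) and (B) hold.

Suppose that (i)–(iii) hold for $j+1$. By (16), $|F|\lesssim T^{-2}(1+T|v_2|)$, so $\int_0^{2T}|F|\,dt\lesssim1/T$. By (2), this proves (B) and the boundedness of $q^j$. It also shows that the source $h^2F_2$ contributes $o(1)$ to $q^j$. Writing $\xi^j=(k,\eta,l)$, the remaining source for $q^j$ is exactly
$$
T^{-2}E(t,0,p)\,\eta_t\,(\xi^j\cdot\mathbf p)\Big[(k+p_1)v_1+(l+p_3)v_3+(p_2-p_1t)v_2\Big].
$$
At $t=T\sigma$ we have
$$\eta_t/T\to1-j\sigma,\qquad \xi^j\cdot\mathbf p\to1,\qquad (p_2-p_1t)/T\to\sigma.$$
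By (i) and (iii), the sum of the first two terms in the bracket converges boundedly, almost everywhere, to
$$\big(-(j-1)+(j+1)\big)H_{j+1}=2H_{j+1}.$$
By (i) and (ii), the measure $v_2\,dt$ concentrates at $\sigma=1/(j+1)$ with mass $D_{j+1}$. Hence $q^j(t_j+t')$ converges to
$$
C_j=\int_0^{1/j}E_j(1/j,\sigma)\,e^{-\sigma^3/3}(1-j\sigma)\Big[2H_{j+1}(\sigma)\,d\sigma+\sigma D_{j+1}\,\delta_{1/(j+1)}(d\sigma)\Big],
$$
where $\delta_{1/(j+1)}$ is the Dirac mass. Both contributions are positive, so (A) holds.

This closes the induction. In particular, $v_3^1(2T)\to H_1(2)>0$. ∎

### 5.2 The nonlinear solution

Fix $\beta$ as in Lemma 8. From now on constants may depend on $m,\delta,J,\beta$, but not on $T$. Set
$$
\mu=\Lambda^{-1/J},\qquad a_P=\mu\Lambda T^{-2},\qquad a_Q=\mu\Omega\Lambda^{-J}T^{-2}.
$$
With $f^*(\xi)=\overline{f(-\xi)}$, take
$$\hat u_0=a_P(P_0+P_0^*)+a_Q(Q_0+Q_0^*).$$
This defines a real divergence-free Schwartz field. Since $\Lambda^J\ge T^{m+1}$,
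$$\|u_0\|_{W^{m,1}}\lesssim a_P+T^ma_Q\lesssim\mu\Lambda T^{-2}.$$
As $\mu\to0$, for large $T$ we get
$$\|u_0\|_{W^{m,1}}\le T^{-2+\delta}\le\nu^\gamma.\tag{17}$$

**Convergence of the series.** On the supports of $P$ and $Q$ we have $\varrho\lesssim1$. On the support of $P$ we have $\chi=1$, $g=\Lambda^{-|k|}$ and $P_2=0$. Thus
$$\|P\|_{\mathcal Y}\lesssim\Lambda^{-1+\beta}.$$
On the support of $Q$ we have $g=\Lambda^{|k|}/\Omega$. Omitting the bump function,
$$|Q_2|\le|\xi_t|^{-2},\qquad |Q|\lesssim|\xi_t|^{-1}+\int_0^t|\xi_{t'}|^{-2}dt'.$$
So $|Q|$ and $\int_0^t|Q_2|$ are $O(1)$. They are $O(1/R)$ while $\xi$ is inactive, which compensates for $\chi=\Omega^6\le R$. Hence
$$\|Q\|_{\mathcal Y}\lesssim\Lambda^{J+\beta}/\Omega.$$
The fields $P^*$ and $Q^*$ have the same norms as $P$ and $Q$.

Let $C_*=CT^2\log T$ be the constant of Proposition 7. Put $\zeta=\mu\Lambda^{2\beta}$, which tends to $0$. Since $\Lambda^\beta$ is a positive power of $T$, for large $T$ we have
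$$8C_*\big(a_P\|P\|_{\mathcal Y}+a_Q\|Q\|_{\mathcal Y}\big)\le\zeta.$$
By (5), the solution exists on $[0,2T]$ and
$$\|V^{(j)}\|_{\mathcal Y}\le T^{-2}\zeta^j.\tag{18}$$

**The leading term.** On the support of $\psi(\cdot-(1,T,1))$ we have $W\ge\Lambda^{1-2J\beta}/\Omega$. Therefore
$$|\ell(Z)|\lesssim\Omega\Lambda^{-1+2J\beta}\|Z\|_{\mathcal Y}\quad\text{for every }Z.\tag{19}$$

Expand $V^{(j)}$ into binary trees with $j$ leaves, each labelled $P$, $P^*$, $Q$ or $Q^*$. Let $i_P$ be the number of leaves $P$ minus the number of leaves $P^*$, and define $i_Q$ likewise. For $j\le J$, the tree is supported within $J\beta$ of
$$i_Q(J,T,1)-i_Pe_1.$$
Since $3J\beta<1$, it contributes to $\ell$ only if $i_Q=1$ and $i_P=J-1$. It must then have exactly one leaf $Q$ and $J-1$ leaves $P$.

Among these trees, those that attach the leaves $P$ to $Q$ one at a time sum to
$$(a_PT^2)^{J-1}a_Q\,\mathcal L^{J-1}Q=\Omega\Lambda^{-2}T^{-2}\,\mathcal L^{J-1}Q.$$
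Every other such tree contains $\mathcal B(P,P)$, which is supported in $\{n=0\}$. By the second assertion of Proposition 7, these trees have total norm $O(\Omega^{-1}T^{-2}\zeta^J)$. By (18), the terms with $j>J$ have total norm $O(T^{-2}\zeta^{J+1})$.

Using (19) and $\zeta^J=\Lambda^{-1+2J\beta}$, we obtain
$$
\ell(V)=\Omega\Lambda^{-2}T^{-2}\Big[\ell(\mathcal L^{J-1}Q)+O\big(\Lambda^{4J\beta}(\zeta+\Omega^{-1})\big)\Big].
$$
The error tends to $0$, because $(4J+2)\beta<1/J$ and $\Lambda\le\Omega$. Lemma 8 therefore gives
$$|\ell(V)|\gtrsim T^{-2+1/48-2\delta}.$$

**Conclusion.** The functions $\psi(\xi-(1,T,1))$ and $T^2\eta^{-2}\psi(\xi-(1,T,1))$ have Fourier transforms bounded in $L^1$, uniformly in $T$. Hence
$$
|\ell(V)|\lesssim\|U_3(2T)\|_{L^\infty},\qquad T^2|\ell(V)|\lesssim\|\partial_y^2U_3(2T)\|_{L^\infty}.
$$
Since $1/48-2\delta>1/50$, for large $T$ we conclude that
$$\|u(2T)\|_{L^\infty}\ge T^{-2+1/50},\qquad\|U(2T)\|_{C^2}\ge T^{1/50}.$$
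Together with (17) and $T^{1/50-\delta}\ge\nu^{-1/200}$, this proves Theorem 2. ∎

The Corollary follows from Theorem 1 with $m=2$ and from Theorem 2.
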